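\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=27mm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Zd}{\Z^2_{\Diamond}}
\newcommand{\C}{\mathcal C}
\newcommand{\din}{\partial_{\rm in}}
\newcommand{\dout}{\partial_{\rm out}}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Phase Coexistence from $\lambda=4.7$ and the Exact Range of Exponentially Slow Mixing for the Hard-Core Model on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hard-core model on $\Z^2$ is expected to have a single phase transition, at activity $\lambda_c\approx3.796$. Multiple Gibbs states were known to exist for $\lambda>5.3506$, by a Peierls argument that provably cannot go below $4.8771$. We show that they exist for all $\lambda\ge4.7$. The proof uses a contour along which many sites are forced to be occupied, and its numerical part can be checked by hand.

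We also show that Glauber dynamics on the even $n\times n$ torus needs time $e^{\Omega(n)}$ to mix at every activity with multiple Gibbs states, and mixes in time $e^{o(n)}$ at every other activity. The set of activities with multiple Gibbs states is open, so the Gibbs state is unique at any critical point.
\end{abstract}

\section{Introduction}

In the hard-core model with activity $\lambda>0$, an independent set $I$ of a finite graph has probability proportional to $\lambda^{|I|}$. A Gibbs state on $\Z^2$ is a measure on independent sets with these conditional laws in finite regions. Let $\C$ be the set of activities at which there is more than one Gibbs state. Numerical work \cite{bet} suggests that $\C=(\lambda_c,\infty)$ with $\lambda_c\approx3.796$. It is not known that $\C$ is an interval \cite{hp}, and on some other graphs it is not \cite{bhw}.

Sinclair, Srivastava, \v Stefankovi\v c and Yin \cite{sssy} proved uniqueness for $\lambda<2.538$, and Dobrushin \cite{dob} proved coexistence for large $\lambda$. Blanca, Galvin, Randall and Tetali \cite{bgrt} identified Peierls contours with a class of self-avoiding walks, the \emph{taxi walks}, and obtained coexistence for $\lambda>5.3646$. With Chen \cite{bcgrt} they lowered this to $5.3506$, which to our knowledge is the best earlier bound. They also showed that no estimate of the number of taxi walks can bring their argument below $4.8771$.

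\medskip\noindent{\bf The first result}: We pass that barrier.

\begin{theorem}\label{main}
The hard-core model on $\Z^2$ has multiple Gibbs states at every activity $\lambda\ge4.7$.
\end{theorem}

Glauber dynamics repeatedly picks a uniformly random site and resamples it given the others. Exponentially slow mixing on the torus was proved for large $\lambda$ by Borgs et al.\ \cite{bc7}, for an explicit range by Randall \cite{randall}, and for $\lambda>5.3646$ in \cite{bgrt}. It is conjectured that slow mixing sets in exactly where coexistence does (see \cite{bgrt}).

\medskip\noindent{\bf The second result}: On the torus we confirm this on the exponential scale, with no restriction on $\lambda$.

\begin{theorem}\label{mix}
Let $\tau_n$ be the mixing time of Glauber dynamics on the $n\times n$ torus, $n$ even.
\begin{enumerate}
\item[(a)] If $\lambda\in\C$, then $\tau_n\ge e^{cn}$ for some $c=c(\lambda)>0$ and all large $n$.
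\item[(b)] If $\lambda\notin\C$, then $\tau_n=e^{o(n)}$.
\item[(c)] The set $\C$ is open.
\end{enumerate}
\end{theorem}

In particular mixing is slow for $\lambda\ge4.7$, and there is a largest activity with a unique Gibbs state, which is less than $4.7$. We do not prove that $\C$ is an interval, and we do not treat boxes with free boundary.

\medskip\noindent{\bf Techniques}: Theorem \ref{main} starts from the shift map of \cite{dob,bc7,gk} and the taxi walks of \cite{bgrt}, and gains in three places. We choose the contour so that specified sites on both sides of it must be occupied. We use the fact that the shifted configuration has a vacant curve in it, which is itself exponentially unlikely. Finally, contours avoid not only their own vertices but also the neighbors of those vertices. We exploit this with a finite-memory count in the style of \cite{pt}.

Theorem \ref{mix} rests on a proof that coexistence forces minority clusters to decay exponentially. The method is adapted from the dichotomy theorems of Duminil-Copin, Sidoravicius and Tassion \cite{dst} for the random-cluster model and of Duminil-Copin, Glazman, Peled and Spinka \cite{dgps} for the loop $O(n)$ model. It uses the symmetric domains of Beffara and Duminil-Copin \cite{bdc}. The bottleneck on the torus is modeled on that of Gheissari and Lubetzky \cite{gl}.

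Section \ref{back} collects facts on crossings and contours. Sections \ref{coex} and \ref{mixing} prove Theorems \ref{main} and \ref{mix}, and Section \ref{count} carries out the weighted count of contours.

\section{Combinatorial background}\label{back}

Throughout, $q=1/(1+\lambda)$ and $p=1-q$. We write $\Lambda_m=[-m,m]^2$ and $D_N=\{(x,y):|x|+|y|\le2N\}$.

\subsection{Spins and crossings}

Give a site spin $+$ if it is even and occupied, or odd and vacant. Give it spin $-$ otherwise. For finite $U$ and spins $\xi$ outside $U$, let $\mu_U^\xi$ be the hard-core measure on $U$ in which neighbors of occupied sites of $\xi$ are forced to be vacant.

We use the following standard facts \cite{bs,ghm}. In the spin order, $\mu_U^\xi$ is positively associated (FKG) and increases with $\xi$. As $U$ grows, $\mu_U^+$ decreases to a Gibbs state $\mu^+$, and $\mu_U^-$ increases to a Gibbs state $\mu^-\le\mu^+$. Both are tail trivial and invariant under parity-preserving automorphisms, and $\lambda\in\C$ if and only if $\mu^+\ne\mu^-$. An automorphism that exchanges the parities reverses all spins.

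A \emph{path} takes nearest-neighbor steps, and a \emph{$*$-path} may also step diagonally. By planar duality, a rectangle has a $+$ left-right $*$-crossing if and only if it has no $-$ top-bottom crossing. The event that a given $*$-circuit is the outermost $+$ one in some region does not depend on its interior $U$, so conditioning on this event gives the law $\mu_U^+$ inside. We use leftmost and highest crossings in the same way.

\begin{lemma}\label{square}
Let $Q$ be a square with an even number of sites per side, and let $U\subseteq Q$. Suppose $\xi$ is $+$ at all outside neighbors of $U$, except possibly in the rows just above and below $Q$. Then with $\mu_U^\xi$-probability at least $1/2$, $Q$ has a left-right $*$-crossing whose sites in $U$ are all $+$. The same holds with the axes exchanged.
\end{lemma}

\pf By monotonicity we may take $U=Q$, with $+$ on the left and right and $-$ above and below. A quarter turn about the center exchanges the parities, so it preserves this measure. It exchanges $+$ left-right $*$-crossings with $-$ top-bottom $*$-crossings, and one of the two always exists. \qed

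\subsection{Contours and taxi walks}

A \emph{droplet} is a finite set $W$ such that $W$ and its complement are connected, and every \emph{cut edge} (an edge leaving $W$) joins an even site of $W$ to an odd site outside. Let $\din W$ and $\dout W$ be the sets of these even and odd endpoints. Let $n$ be the number of cut edges. We only consider droplets with $n>20$.

Let $\Zd$ be the square lattice whose vertices are the midpoints of the edges of $\Z^2$, two being adjacent if the edges are perpendicular and share an endpoint. A step of $\Zd$ \emph{pivots} about that endpoint.

The cut edges are dual to a simple cycle, so each face contains none or two of them. These two are perpendicular, since by parity two opposite cut edges would force all four. Hence the cut edges form an \emph{induced} cycle $\Gamma$ of $\Zd$, the \emph{contour}.

The contour turns when two consecutive steps pivot about the same site, that is, once for each site with three cut edges. The turn is \emph{outer} or \emph{inner} according as this site lies in $\dout W$ or $\din W$. The fourth neighbor of the site is the \emph{base} of the turn. Outer turns all have the same sense, and inner turns have the opposite sense. No site has four cut edges, so $\Gamma$ consists of straight \emph{segments} of length at least $2$; this is the taxi condition of \cite{bgrt}. Outer and inner pivots alternate along a segment. Therefore \emph{a segment has odd length exactly when the turns at its ends have the same type}.

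A \emph{pinch} is a site with exactly two cut edges, opposite each other. No step pivots about a pinch, so $\Gamma$ turns at both of these edges. Let $P$ be the number of pinches.

\begin{lemma}\label{size}
For a unit vector $e$, exactly $n/4$ cut edges leave $W$ in direction $e$. The set $T=\dout W\cup(\din W+e)$ consists of $3n/4-P$ odd sites.
\end{lemma}

\pf Every odd $u\in W$ has $u-e\in W$. So the number of cut edges in direction $e$ is the number of even sites of $W$ minus the number of odd ones, which does not depend on $e$. At a site of $\din W\cup\dout W$, the number of cut edges minus the number of pivots is $1$, or $2$ at a pinch. Summing gives $|\din W|+|\dout W|=n-P$. The two sets forming $T$ share $n/4$ sites. \qed

We record a contour by the cyclic word of its segment lengths. We write $\ell$ for any letter that is at least $6$, and $k^+$ for any letter that is at least $k$.

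\begin{lemma}\label{bases}
(a) Two turns with the same base are either joined by one or two $3$-segments, or form a \emph{neck}: no other turn has that base, and all four segments at the two turns have length $2$. Both turns of a $3$-segment have the same base $b$, and two opposite diagonal neighbors of $b$ lie across $\Gamma$ from $b$.

(b) Suppose both segments next to a $3$-segment with base $b$ have length $4$ or $\ell$. Then seven of the eight sites at graph distance $2$ from $b$ lie across $\Gamma$ from $b$. The eighth, called the \emph{root}, is on the same side as $b$ and has two opposite diagonal neighbors across $\Gamma$. A root is not a base, and different segments have different roots.
\end{lemma}

\pf (a) Turns at perpendicular neighbors of $b$, say $b+e_1$ and $b+e_2$, are exactly the two ends of a $3$-segment. The sites $b+2e_1$, $b+2e_2$, $b+e_1+e_2$ and $b\pm(e_1-e_2)$ are then across $\Gamma$. Turns at all four neighbors would give $n=12$. If there are turns at $b\pm e_1$ only, then $b\pm e_2$ are pinches, and this gives the four segments of length $2$.

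(b) Keep these coordinates and put $b'=b-e_1-e_2$. The next segment after the turn at $b+e_1$ pivots successively about
\[b+e_1,\quad b+e_1-e_2,\quad b-e_2,\quad b-2e_2,\quad b'-e_2,\]
as far as its length allows. As its length is at least $4$, the site $b-2e_2$ is across $\Gamma$ and $b'$ is not. As its length is not $3$ or $5$, there is no turn at $b-e_2$ or $b'-e_2$. The other neighboring segment is symmetric. So $b-2e_1$ is across $\Gamma$, and no neighbor of $b'$ carries a turn. The only other possible base with root $b'$ is $b'-e_1-e_2$, and then $\Gamma$ would close up with $n=20$. \qed

\begin{lemma}\label{words}
The word of a contour contains none of the following words or their reversals:
\[3^+33,\quad 353,\quad 5^+35,\quad 4^+353^+,\quad 555,\quad 2355,\quad 53223,\quad 233223.\]
\end{lemma}

\pf The parities of the lengths determine the senses of the turns. Draw the word, using $k$ steps for a letter $k^+$, and add two steps of the neighboring segment at each end that is not a letter $k^+$. The path obtained is a polygon with one edge missing. Its sides are $(3,3,3,3)$ for the first word, $(3,5,3,5)$ for the next three, $(5,5,5,5)$ for the fifth, $(5,5,3,2,2,3)$ for the next two, and $(3,3,2,2,3,3,2,2)$ for the last. This is impossible in an induced cycle of length greater than $20$. \qed

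Let $F=F(W)$ consist of the bases of outer turns, the bases of inner $3$-segments, and all roots. For $W\subseteq D_N$, let $B$ be the number of cut edges that leave $D_N$. The following estimate is proved in Section \ref{count}.

\begin{theorem}\label{sum}
Put $z=0.6443$, $p_0=47/57$ and $t=1.0061$. There is a constant $C_0$ such that for all $N$ and $n>20$,
\[\sum_W z^n\,p_0^{|F|}\,t^{P+B}\le C_0n^4,\]
where the sum is over droplets $W$ with $0\in W\subseteq D_N$ and $n$ cut edges.
\end{theorem}

\section{Proof of Theorem 1.1}\label{coex}

We prove the following statement.

\begin{theorem}\label{perc}
If $\lambda\ge4.7$, then with positive $\mu^+$-probability there is an infinite $+$ path.
\end{theorem}

Theorem \ref{main} follows from this and a theorem of Gandolfi, Keane and Russo \cite{gkr}. Their theorem concerns positively associated measures on $\{0,1\}^{\Z^2}$ that are invariant under translations and axis reflections, and ergodic under each unit translation. If the $1$'s percolate, then all $*$-clusters of $0$'s are almost surely finite.

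Suppose that $\mu^+=\mu^-$. By Theorem \ref{perc} and symmetry there is an infinite $-$ path. View the even sites as a rotated copy of $\Z^2$, and label the vacant ones $1$. The even neighbors of the odd sites of the $-$ path form an infinite cluster of $1$'s. The even sites of an infinite $+$ path lie in an infinite $*$-cluster of $0$'s. This contradicts \cite{gkr}.

\subsection{The contour and its properties}

Fix $2\le k<N$, and sample from $\mu=\mu^+_{D_N}$, which is simply the hard-core measure on $D_N$. Set all spins outside $D_N$ to $+$, and let $K$ be the infinite nearest-neighbor $+$ cluster. Call a droplet \emph{clear} if both ends of every cut edge are vacant.

\begin{lemma}\label{contour}
If $D_k\cap K=\emptyset$, there is a clear droplet $W$ with $D_k\subseteq W\subseteq D_N$ such that $F(W)\subseteq D_N$ and every site of $F(W)$ is occupied.
\end{lemma}

\pf Consider the clear droplets $W$ with $D_k\subseteq W\subseteq\Z^2\setminus K$ such that the base of every outer turn lies in $K$. The component of $\Z^2\setminus K$ containing $D_k$ is one of them. Indeed, a cut edge of this component joins a $-$ site to a $+$ site of $K$. The $+$ site cannot be even, since its neighbors would then be $+$. So it is odd and vacant, and the $-$ site is even and vacant. The site of an outer turn lies in $K$, and so its fourth neighbor does too.

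Let $W$ be minimal under inclusion in this family. Bases of outer turns are even sites of $K$, so they are occupied. Each has another even site of $K$ at distance $2$. By Lemma \ref{bases}(b), roots of outer segments are therefore occupied. All these sites lie in $D_N$: a root is the midpoint of two sites of $W$, and a site with three neighbors in $D_N$ has its fourth there as well.

Every other site $u\in F(W)$ is an odd site of $W$ with two opposite diagonal neighbors $u\pm d\notin W$. In particular $u\notin D_k$, and the four neighbors of $u$ lie in $\din W$ and are vacant. Suppose $u$ is vacant, and let $W'$ be the component of $W\setminus\{u\}$ containing $D_k$.

A path from $u+d$ to $u-d$ outside $W$, closed up through $u$, separates two neighbors of $u$ from the other two. So $W'$ contains at most two of them. The complement of $W'$ is connected, since each discarded component is adjacent to $u$, and each discarded neighbor of $u$ is adjacent to $u+d$ or $u-d$. The only new cut edges are at $u$, where there is no turn. Thus $W'$ is a smaller member of the family, a contradiction. \qed

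\subsection{The Peierls argument}

Fix a droplet $W\subseteq D_N$ with $F\subseteq D_N$. Let $E_W$ be the event that $W$ is clear and $F$ is occupied. We bound $\mu(E_W)$ in three steps.

First, deleting any subset of $F$ from a configuration in $E_W$ leaves $W$ clear. Hence
\begin{equation}\label{e1}
\mu(E_W)\le p^{|F|}\mu(W\text{ clear}).
\end{equation}

Second, if $W$ is clear in $I$, put $I'=(I\setminus W)\cup((I\cap W)+e)$. Sites of $I\cap W$ are not in $\din W$, so the shifted sites stay in $W$. Since $\dout W$ is vacant, $I'$ is independent, and the set $T$ of Lemma \ref{size} is vacant in $I'$. The $n/4$ sites $v\in W$ with $v-e\notin W$ are even and vacant in $I'$, and all their neighbors lie in $T$. So any subset of them can be added, and $I$ and the subset can be recovered from the result. Hence
\begin{equation}\label{e2}
\mu(W\text{ clear})\le q^{n/4}\mu(T\text{ vacant}).
\end{equation}

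Third, the odd sites of $D_N$ form a rotated $2N\times2N$ array. Choose a row and a column of this array that together contain at most $n/N$ sites of $T$. Order the array by decreasing $\ell^1$ distance, in array coordinates, from their intersection. Each site $u$ off this row and column is the first site of some $2\times2$ block.

By FKG, the probability that $u$ is vacant given that the earlier sites of $T$ are vacant is at most its probability given that all odd sites outside the block are vacant. Under the latter conditioning, a subset $S$ of the block is the occupied one with probability proportional to $\lambda^{|S|}q^{|N(S)|}$, where $N(S)$ is its neighborhood. So this probability is $1/(1+\varepsilon)$, where
\[\varepsilon=\frac{\lambda q^4+2\lambda^2q^6+\lambda^2q^7+3\lambda^3q^8+\lambda^4q^9}{1+3\lambda q^4+2\lambda^2q^6+\lambda^2q^7+\lambda^3q^8}.\]
At most $B$ sites of $T$ lie outside $D_N$. With \eqref{e1}, \eqref{e2} and Lemma \ref{size} we get
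\begin{equation}\label{e3}
\mu(E_W)\le p^{|F|}q^{n/4}(1+\varepsilon)^{-j}\quad\text{for some } j \text{ with }\ \tfrac{3n}4-P-B-\tfrac nN\le j\le\tfrac{3n}4 .
\end{equation}

At $\lambda=4.7$ we have $p=p_0$, $q=q_0=10/57$ and $\varepsilon>0.006209/1.01486>0.0061$. For $\lambda\ge4.7$ write $q=q_0e^{-s}$ with $s\ge 0$. The denominator of $\varepsilon$ decreases with $\lambda$, so $\varepsilon\ge0.0061e^{-9s}$. By convexity $1+\varepsilon\ge te^{-0.06s}$. Also $p\le p_0+q_0s\le p_0e^{0.22s}$. A segment of length $2$ or $3$ accounts for at most one site of $F$, and a longer one for at most two, so $|F|\le n/2$. Since $0.22/2+0.06\cdot3/4<1/4$, inequality \eqref{e3} gives
\[\mu(E_W)\le p_0^{|F|}q_0^{n/4}t^{-j}\le\bigl(q_0^{1/4}t^{-3/4+1/N}\bigr)^np_0^{|F|}t^{P+B}.\]

Now $q_0^{1/4}t^{-3/4}=0.644244\ldots$, and a droplet containing $D_k$ has $n\ge k$. For large $N$, Lemma \ref{contour} and Theorem \ref{sum} therefore give
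\[\mu(D_k\cap K=\emptyset)\le\sum_{n\ge k}C_0n^4\Bigl(\frac{0.64425}{0.6443}\Bigr)^n.\]
Fix $k$ so that this is at most $1/2$. Letting $N\to\infty$, we find that for every $r$, with $\mu^+$-probability at least $1/2$, a $+$ path joins $D_k$ to the complement of $D_r$. This proves Theorem \ref{perc}. \qed

\section{Proof of Theorem 1.2}\label{mixing}

In this section $\lambda>0$ is arbitrary.

\subsection{Crossings of a strip}

Let $h\ge24$ be a multiple of $4$, and let $\pi$ be the Gibbs measure on $\Z\times[1,h]$ with $+$ above and $-$ below. It is unique because the strip is one-dimensional. So it is invariant under even horizontal translations and under $x\mapsto-x$. It is also invariant under $y\mapsto h+1-y$, which reverses spins.

\begin{lemma}\label{rsw}
There is $\kappa\in(0,1)$, depending only on $\lambda$ and continuously so, such that $[0,L]\times[1,3h/4]$ has a $+$ left-right $*$-crossing with $\pi$-probability at least $\kappa^{L/h+1}$.
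\end{lemma}

\pf We work in the rows $h/4+1,\dots,3h/4$, and in this proof all paths are $+$ $*$-paths. Let $H[a,b]$ and $V[a,b]$ be the events that the part of these rows with $a\le x\le b$ is crossed horizontally and vertically. Duality and the spin-reversing symmetry give
\[\pi(H[a,b])+\pi(V[a,b])\ge1.\]
Let $w$ be the least integer with $w\ge\lfloor h/8\rfloor$ and $\pi(V[1,w])\ge1/2$. If there is none, the lemma is immediate.

We claim that $\pi(H[0,w])\ge q^2/8$. If $w>\lfloor h/8\rfloor$, then $\pi(H[1,w-1])\ge1/2$. A crossing can be extended by an odd site at each end, and each such site is $+$ with conditional probability at least $q$. If $w=\lfloor h/8\rfloor$, then with probability at least $1/4$ both $V[-w-1,-1]$ and $V[w+1,2w+1]$ occur. Condition on the leftmost crossing for the first and the rightmost for the second. As $3w+3\le h/2$, Lemma \ref{square} applies to the region between them, and the claim follows.

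By FKG, $H[0,w]\cap V[1,w]$ has probability at least $a=q^2/16$. On this event choose a horizontal crossing that meets column $0$ only at its first site $(0,y)$. Its second site is joined to the top row within $1\le x\le w$. Let $y_*$ be a conditional median of $y$. Using $x\mapsto-x$, we see that each of the following exists with probability at least $a/2$:
\begin{itemize}
\item a path $\alpha$ crossing $-w\le x\le0$ and meeting column $0$ only at its end $(0,y_1)$, with $y_1\ge y_*$;
\item a path $\beta$ in $1\le x\le w$ from a site $(1,y_2)$ with $y_2\le y_*+1$ to the top row.
\end{itemize}
Both exist with probability at least $a^2/4$. Condition on the highest $\alpha$, and on the $\beta$ farthest from the top left corner of its rectangle. We show that they are joined with conditional probability at least $1/2$. If $y_2\ge y_1$ they are $*$-adjacent, so assume $y_2<y_1$.

Let $\theta(x,y)=(1-x,y)$, which exchanges the parities. Join $\alpha$ to $\theta\alpha$ and $\beta$ to $\theta\beta$ by horizontal edges, obtaining curves $\bar\alpha$ and $\bar\beta$. Let $R$ be the rectangle $-w\le x\le w+1$, with one extra row at the bottom. Define three subsets of $R$:
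\begin{itemize}
\item $U$, the sites strictly below $\bar\alpha$ and strictly inside the region enclosed by $\bar\beta$ and the top side;
\item $X$, the sites with $x\le0$ on or above $\bar\alpha$;
\item $Y$, the sites with $x\ge1$ strictly below $\bar\alpha$ and not in $U$.
\end{itemize}
Then $R\setminus U$ is partitioned into $X,\theta X,Y,\theta Y$, and these sets cover the boundary of $R$ in four arcs, in this cyclic order. Let $\xi$ be $+$ on $X\cup Y$ and $-$ on $\theta X\cup\theta Y$.

The conditioning has not examined $U$, and the neighbors of $U$ in $X\cup Y$ lie on $\alpha\cup\beta$. So the conditional law in $U$ dominates $\mu_U^\xi$. By duality, either $X$ is joined to $Y$ by $+$ sites of $U$, or $\theta X$ is joined to $\theta Y$ by $-$ sites of $U$. The map $\theta$ preserves $\mu_U^\xi$ and exchanges these events, so the first has probability at least $1/2$. A path from $X$ to $Y$ crosses $\bar\alpha$ at $\alpha$ and $\bar\beta$ at $\beta$, so it joins them.

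Thus, with probability at least $a^2/8$, column $-w$ is joined within $|x|\le w$ to a site of the top row with $x\ge1$. This event and its image under $x\mapsto-x$ together imply $H[-w,w]$. Hence $\pi(H[-w,w])\ge a^4/64$. Translates of $H[-w,w]$, spaced by the even one of $w-1$ and $w$, can be glued by even translates of $V[1,w]$. This uses $O(L/h+1)$ increasing events, and FKG completes the proof. \qed

\subsection{Exponential decay}

Say that \emph{minority clusters decay} if for some $c>0$ and all large $k$,
\[\mu^+(\text{a $-$ $*$-path joins $0$ to the boundary of }\Lambda_k)\le e^{-ck}.\]
A similar bound then holds from odd sites, since the neighbors of an odd $-$ site are $-$. Put $\delta=\kappa^{200}/20$.

\begin{lemma}\label{crit}
Let $m\ge48$, and let $A$ be a decreasing event depending only on $\Lambda_m$. If $\mu^-(A)\ge1/2$ and $\mu^+_{\Lambda_{9m}}(A)<\delta$, then minority clusters decay.
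\end{lemma}

\pf Let $A^{(J)}$ be the event that the translate of $A$ occurs in each of the boxes $\Lambda_m+(20mj,0)$, $1\le j\le J$. Let $\nu_h$ be the measure on the strip $|y|\le m+h$ with $+$ boundary condition, and put
\[r(h)=\liminf_{J\to\infty}\nu_h(A^{(J)})^{1/J}.\]
This is nondecreasing in $h$. We suppose that minority clusters do not decay, and derive a contradiction in three steps.

\emph{Step 1: $r(h)\ge1/4$ for large $h$.} Choose $\eta>0$ with $e^{-40\eta m}\ge1/2$. By symmetry and pigeonhole, there are $k$ and a site $v$ on the right side of $\Lambda_k$ such that a $-$ $*$-path in $\Lambda_k$ joins $0$ to $v$ with $\mu^+$-probability greater than $e^{-\eta k}$. The same is true under $+$ boundary condition on any large enough region. Reflecting in the column $x=k$ and using FKG, we join $0$ to $(2k,0)$ with probability at least $e^{-2\eta k}$.

Chain such connections along two even rows, one above $m+k$ and one below $-m-k$. Close the ends with two columns of $-$ spins. For large $h$ this produces a $-$ $*$-circuit around all $J$ boxes, with $\nu_h$-probability at least $c'e^{-40\eta mJ}$, where $c'>0$ does not depend on $J$. Given the outermost such circuit in a large rectangle, $A^{(J)}$ has probability at least $\mu^-(A^{(J)})\ge2^{-J}$.

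\emph{Step 2: $r(3h/4)\ge\kappa^{40m/h}r(h)$ if $4\mid h$ and $h\ge24$.} Given the spins in $|y|\le m$, the two remaining strips are independent, and each dominates a copy of $\pi$. By Lemma \ref{rsw}, with conditional probability at least $\kappa^{40mJ/h+O(1)}$, both have $+$ $*$-crossings in $|y|\le m+3h/4$ that run past all the boxes. Raising spins to $+$ on and next to two end columns costs a factor independent of $J$, and creates a $+$ $*$-circuit around the boxes. Given the outermost such circuit in the rectangle so formed, $A^{(J)}$ has probability at most $\nu_{3h/4}(A^{(J)})$.

Let $h_i$ be the least multiple of $4$ that is at least $(5/4)^im$. Then $3h_{i+1}/4\le h_i$ and $\sum_i m/h_i\le5$. Steps 1 and 2 give $r(h_0)\ge\kappa^{200}/4$.

\emph{Step 3: $r(h_0)\le4\delta$.} Immediately to the left and to the right of each box, place a square of side $2(m+h_0)+2\le7m$ that spans the strip. By Lemma \ref{square}, conditionally on $A^{(J)}$, the strip has $+$ top-bottom $*$-crossings in all $2J$ squares with probability at least $4^{-J}$. Condition on the leftmost crossing in each left square and the rightmost in each right square. The boxes then lie in disjoint regions with $+$ boundary, each contained in a translate of $\Lambda_{9m}$. Hence $4^{-J}\nu_{h_0}(A^{(J)})\le\delta^J$.

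Since $4\delta<\kappa^{200}/4$, we have a contradiction. \qed

Let $A_m$ be the event that $[-m+1,m]^2$ has a $-$ left-right $*$-crossing.

\begin{theorem}\label{equiv}
The following are equivalent: (i) $\lambda\in\C$; (ii) minority clusters decay; (iii) $\mu^+_{\Lambda_{9m}}(A_m)<\delta$ for some $m\ge48$.
\end{theorem}

\pf Under (i), the mean spin per site is larger for $\mu^+$ than for $\mu^-$. Let $A$ be the event that the average spin in $\Lambda_m$ is below the midpoint of these two means. By the ergodic theorem $\mu^-(A)\to1$ and $\mu^+_{\Lambda_{9m}}(A)\le\mu^+(A)\to0$. So Lemma \ref{crit} gives (ii).

By a quarter turn, $\mu^-(A_m)$ is the $\mu^+$-probability of a $+$ top-bottom $*$-crossing. This is at least the $\mu^-$-probability of one, which is at least $1-\mu^-(A_m)$. So $\mu^-(A_m)\ge1/2$, and (iii) implies (ii) by Lemma \ref{crit}. Finally, (ii) gives $\mu^+(A_m)\to0$, which implies both (i) and (iii). \qed

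For fixed $m$, both sides of (iii) are continuous in $\lambda$. This proves Theorem \ref{mix}(c).

\subsection{Glauber dynamics on the torus}

Let $\rho$ be the hard-core measure on the $n\times n$ torus.

\medskip\noindent{\bf Proof of Theorem \ref{mix}(a)}: Put $r=\lfloor n/30\rfloor$. Take three vertical and three horizontal bands of width $3r$, spaced as evenly as possible. Let $S$ be the increasing event that each band contains a non-contractible $+$ cycle. A unit translation turns $S$ into the corresponding event for $-$ cycles, which is disjoint from $S$. So $\rho(S)\le1/2$.

Suppose an update at $v$ leaves $S$. Afterwards some band is traversed by a $-$ $*$-path through $v$. So before the update the following decreasing event $G_v$ held: a $-$ $*$-path joins a $*$-neighbor of $v$ to the boundary of $v+\Lambda_r$.

This box misses two bands of each direction. On $S$, their cycles contain a $+$ circuit around the box, inside a fixed rectangle that does not wrap around the torus. Condition on the outermost $+$ circuit in that rectangle and on everything outside it. The law inside is some $\mu_U^+$, under which $S$ and $G_v$ are negatively correlated, and $\mu^+_U(G_v)\le\mu^+(G_v)$. By Theorem \ref{equiv},
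\[\rho(S\cap G_v)\le\mu^+(G_v)\rho(S)\le e^{-c''n}\rho(S)\]
for some $c''>0$ and all large $n$. Thus $S$ has conductance at most $e^{-c''n}$. A set of measure at most $1/2$ and conductance $\Phi$ forces $\tau_n\ge1/(4\Phi)$ \cite[Chapter 7]{lp}, and (a) follows. \qed

\noindent{\bf Proof of Theorem \ref{mix}(b)}: Fix $J\ge3$, and rows $y_0,\dots,y_{J-1}$ spaced as evenly as possible, with indices modulo $J$. Let $B_i$ be the cylinder strictly between $y_{i-1}$ and $y_{i+1}$. Take any two boundary conditions for $B_i$, and let $\rho_1,\rho_2$ be the resulting laws of row $y_i$. We claim that these can be coupled to agree with probability $e^{-o(n)}$, uniformly in the boundary conditions.

Each site of row $y_i$ is at distance of order $n/J$ from the boundary of $B_i$, and $\mu^+=\mu^-$. Coupling both laws monotonically with the one for $+$ boundary condition therefore gives $o(n)$ disagreements in expectation. So with probability at least $1/2$, the two occupied sets $I_1,I_2$ in the row differ in at most $s=o(n)$ sites. In that case, deleting particles shows that
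\[\rho_j(I_1\cap I_2)\ge(1+\lambda)^{-s}\rho_j(I_j),\qquad j=1,2.\]
Each set arises as $I_1\cap I_2$ from only $e^{o(n)}$ such pairs. Hence $\sum_I\min(\rho_1(I),\rho_2(I))\ge e^{-o(n)}$, as claimed.

Consider the chain that resamples a uniformly chosen $B_i$. With probability $J^{-J}$ it updates $B_0,\dots,B_{J-1}$ in order. Couple two copies so that they agree on $y_0$, then on $y_1$, and so on. Once they agree on two consecutive chosen rows, sample the region between these rows identically. The last update has the same boundary condition in both copies. So the copies coalesce in $J$ steps with probability $e^{-o(n)}$, and this chain has spectral gap $e^{-o(n)}$.

Within $B_i$, under any boundary condition, Glauber dynamics has gap at least $e^{-Cn/J}$ for large $n$, where $C=C(\lambda)$. This is the usual canonical path bound \cite{sinc}. Vacate one column, and then go around the cylinder converting one column at a time, keeping the column at the front vacant. The complementary encoding of the two endpoints loses only $O(n/J)$ sites.

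Combining the two Poincar\'e inequalities, Glauber dynamics on the torus has gap at least $e^{-Cn/J-o(n)}$. Its spectrum is nonnegative, so $\tau_n$ is at most $O(n^2)$ divided by the gap. As $J$ is arbitrary, (b) follows. \qed

\section{Taxi walks: the weighted count and its limits}\label{count}

It remains to prove Theorem \ref{sum}. The \emph{plain weight} of a segment of length $k$ is $z^k$, multiplied by $p_0$ for each of the following that applies:
\begin{itemize}
\item it ends in an outer turn and $k\ne3$;
\item it is an inner $3$-segment that does not follow a $3$-segment;
\item $k$ is $4$ or $\ell$, and the two preceding letters are $43$ or $\ell3$.
\end{itemize}
By Lemma \ref{bases}, the plain weights of a contour multiply to $z^np_0^{|F|}$, times one extra factor $p_0$ for each neck of outer turns.

The \emph{state} at a turn consists of its type and a row of Table \ref{tab}. The row is the one containing the longest listed suffix of the word read so far, and it is named by its first entry. The middle columns give the next row, and a dash marks a letter excluded by Lemma \ref{words}. (The word $553$ is excluded because no letter can follow it.) Odd letters keep the type of the turn, and even letters change it. A star marks the third factor $p_0$ above. The last two columns define a function $f$ on states.

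\begin{table}[ht]\centering
\begin{tabular}{l|ccccc|rr}
suffix&2&3&4&5&$\ell$&$f$ (outer)&$f$ (inner)\\\hline
2&2&23&4&25&$\ell$&1000&907\\
32&322&23&4&25&$\ell$&986&893\\
322&2&3223&4&25&$\ell$&957&871\\
532, 332&5322&23&4&25&$\ell$&928&830\\
5322, 3322&2&--&4&25&$\ell$&774&730\\
4&2&43&4&45&$\ell$&950&865\\
$\ell$&2&$\ell3$&4&45&$\ell$&940&857\\
23&32&233&4&55&$\ell$&843&792\\
3223&32&--&4&--&$\ell$&686&635\\
43&32&--&$4^*$&435&$\ell^*$&666&622\\
$\ell3$&32&--&$4^*$&--&$\ell^*$&631&583\\
25&2&253&4&55&$\ell$&889&812\\
45, $\ell5$&2&233&4&55&$\ell$&848&782\\
55, 235&2&--&4&--&$\ell$&692&640\\\hline
253&532&--&4&--&--&497&456\\
233, 453, $\ell53$&532&--&--&--&--&347&320\\
435&2&--&--&--&--&379&345
\end{tabular}
\caption{States, transitions and the function $f$.}\label{tab}
\end{table}

\begin{lemma}\label{table}
For every state $\sigma$,
\[\sum_{\text{allowed }k}(\text{plain weight of }k)\,f(\text{next state})\le f(\sigma).\]
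In the last three rows this still holds with the left side multiplied by $t$.
\end{lemma}

\pf Before the starred factors, the plain weights are at most the following. The last two columns are sums of geometric series.
\[\begin{array}{l|cccccc}
&2&3&4&5&\text{even }\ell&\text{odd }\ell\\\hline
\text{after an outer turn}&.4152&.2675&.1724&.0916&.1224&.0650\\
\text{after an inner turn}&.3423&.2206&.1421&.1111&.1009&.0789
\end{array}\]
The one exception is the letter $3$ after an inner turn in row $23$, where the bound is $.2675$. Each of the $34$ inequalities is now a sum of at most six products. For example, the outer state in the first row gives
\[.4152\cdot907+.2675\cdot843+.1724\cdot865+.0916\cdot889+.1224\cdot857+.0650\cdot940<998.7.\]
In the order of the table, and including the factor $t$ in the last three rows, the sums are at most
\begin{center}\small
\begin{tabular}{l|ccccccccc}
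outer&998.7&983.7&956.7&925.2&773.2&947.6&938.2&842.2&685.9\\
inner&904.7&890.0&870.1&827.4&730.0&863.9&855.3&791.7&635.0\\\hline
outer&665.4&630.7&888.1&848.0&691.8&496.8&346.8&378.9\\
inner&621.2&582.8&811.5&781.5&639.8&455.5&319.6&344.4
\end{tabular}
\end{center}
None exceeds the corresponding value of $f$. \qed

\noindent{\bf Proof of Theorem \ref{sum}}: Fix a starting turn, a direction and an initial state. A \emph{prefix} is an initial run of segments of the contour of some droplet in $D_N$ with these data, leaving out at least two segments.

Contours lie in the square $|x|+|y|\le2N+\frac12$, whose sides are lines of $\Zd$. The cut edges leaving $D_N$ are the vertices of $\Gamma$ on these sides. So $B\le\sum(k+1)$, where the sum is over segments along the sides and $k$ is the length.

The \emph{full weight} of a segment in a prefix is its plain weight multiplied by
\begin{enumerate}
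\item[(i)] $t$, if its end forms a pinch with the end of an earlier segment;
\item[(ii)] $t^{k+1}$, if it runs along a side of the square;
\item[(iii)] $1/p_0$, if the previous segment has length $2$ and ends in an outer turn with the same base as the end of an earlier segment.
\end{enumerate}
These factors pay for pinches, for $B$, and for necks. Since $zt<1$, the term $z^np_0^{|F|}t^{P+B}$ of a contour is at most a constant times the product of the full weights of all but its last two segments.

We claim that for a prefix in state $\sigma$, the sum of $(\text{full weight})\cdot f(\text{next state})$ over its extensions to a prefix with one more segment is at most $f(\sigma)$. The prefix itself determines whether (ii) or (iii) applies to the next segment.

\emph{Suppose (ii) applies.} A site outside $D_N$ has at most two neighbors in $D_N$. So the segment begins and ends with inner turns, $k$ is odd, and (iii) does not apply. The sum is at most
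\[907\,t^2\frac{(zt)^3}{1-(zt)^2}<432.\]
Every state that allows an odd letter has $f\ge583$.

\emph{Suppose (iii) applies.} The last segment has length $2$, and at least three segments remain. So the two turns with a common base are not joined by one or two $3$-segments. By Lemma \ref{bases}(a) they form a neck, and $k=2$. The sum is at most $907\,tz^2/p_0<460$, while $f(\sigma)\ge774$.

\emph{Suppose neither applies.} If the extension of length $k$ ends in a pinch, then a longer segment would pivot about the pinch, onto a vertex adjacent to an earlier one. As contours are induced cycles, no longer extension exists. In the last three rows Lemma \ref{table} already allows for the factor $t$. In the other rows that factor adds at most $6.1z^k$. But the letter $\max(k+1,6)$ is lost, and it contributed at least $857p_0^2z^{k+4}>100z^k$ to the sum in Lemma \ref{table}. This proves the claim.

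By induction, the prefixes with any given number of segments have total full weight at most $1000/320$. A contour of length $n$ around the origin has $O(n^2)$ choices of starting data, at most $n$ choices for its number of segments, and at most $n$ ways to end. The theorem follows. \qed

The count ignores all near-returns of length greater than $20$, and the Peierls argument ignores odd clusters that do not fit in a $2\times2$ block. Larger tables and blocks should lower $4.7$ somewhat, but we see no way for them to reach $3.796$. By Theorem \ref{equiv}, coexistence at any activity where it holds can in principle be certified by one crossing probability in a finite box. What remains open is whether $\lambda\in\C$ implies $\lambda'\in\C$ for all $\lambda'>\lambda$.

\end{document}
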